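\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main1}{Theorem I}
\newtheorem*{main2}{Theorem II}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\M{\mathcal M}
\def\HH{\mathcal H}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}

\title[The effective potential of a magnetic field]
{Form boundedness and the effective potential\\ of an arbitrary magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the magnetic Laplacian $(i\nabla+\vec a)^2$, with any real vector
potential $\vec a\in L^2_{\rm loc}$ on any open subset of $\R^n$, is equivalent in
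the sense of quadratic forms to the nonmagnetic operator $-\Delta+W$, where
$$
W(x)=\iint \frac{|1-e^{i\Phi(x,y,z)}|^2}{(|x-y|+|y-z|+|z-x|)^{2n+2}}\,dy\,dz
$$
and $\Phi(x,y,z)$ is the magnetic flux through the triangle with vertices $x,y,z$.
The equivalence is given by a gauge transformation with two components, and its
constants depend only on $n$.

This yields necessary and sufficient conditions for the form boundedness of a
distributional potential with respect to $(i\nabla+\vec a)^2$, a description of all
magnetic Hardy inequalities, and two-sided estimates for all eigenvalues and for the
number of bound states. No assumption is made on the size, sign, or regularity of the
magnetic field.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

A magnetic field raises the kinetic energy of a charged particle, much as a repulsive
electric potential does. Quantitative versions of this principle underlie the theory
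of magnetic bottles \cite{AHS}, \cite{HM}, \cite{Iw}, \cite{KS}, eigenvalue estimates
in the spirit of the uncertainty principle \cite{Fef}, \cite{MN}, \cite{Sh1},
\cite{Sh2}, magnetic Hardy inequalities \cite{CK}, \cite{EP}, \cite{LW}, and the
landscape approach to localization \cite{P}.

In this paper we find the electric potential in question for every magnetic field.
Let $\Omega\subseteq\R^n$, $n\ge2$, be an open set, and let
$\vec a\in L^2_{\rm loc}(\Omega)^n$ be real-valued. We consider the operator
$\M=(i\nabla+\vec a)^2$ with the quadratic form
\begin{equation}\label{E:M}
\M[u]=\int_\Omega|\nabla_a u|^2\,dx,\qquad \nabla_a=\nabla-i\vec a,\qquad
u\in C^\infty_0(\Omega).
\end{equation}

Our starting point is the work of Maz'ya and Verbitsky \cite{MV1}, \cite{MV2} (see
also the survey \cite{MV3}), who characterized the second order operators that are
form bounded with respect to the Laplacian. They proved in particular that $\M+q$ has
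this property exactly when $\vec a\cdot\nabla$ and $q+|\vec a|^2$ do. Their theorem
settles when a magnetic field can be treated as a perturbation. A constant field, a
growing field, or an Aharonov--Bohm solenoid cannot be treated in this way. For such
fields the reference form has to be (\ref{E:M}) itself, and the problem is to
describe the distributions $q$ for which
\begin{equation}\label{E:fb}
|\langle q,|u|^2\rangle|\le {\rm const}\;\M[u],\qquad u\in C^\infty_0(\Omega).
\end{equation}
The diamagnetic inequality $|\nabla|u||\le|\nabla_au|$ gives a sufficient condition,
but it discards the field altogether.

Effective potentials have been found for several classes of fields
$B={\rm curl}\,\vec a$. For polynomial fields the right quantity is
$\sum_\alpha|\partial^\alpha B|^{2/(|\alpha|+2)}$; see \cite{HM}, \cite{MN}. Shen
\cite{Sh1}, \cite{Sh2} obtained two-sided eigenvalue estimates under reverse H\"older
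conditions on $|B|$ together with bounds on $\nabla B$. Poggi \cite{P} treated
irregular fields under a directionality assumption. In general $|B|$ is not the right
quantity. For $n\ge3$ it may tend to infinity without making the spectrum discrete
\cite{Iw}, and it vanishes identically in the Aharonov--Bohm case, where a Hardy
inequality holds \cite{LW}. Kondratiev and Shubin \cite{KS} introduced effective
potentials that give sufficient conditions for discreteness of the spectrum. For
general fields, Kondratiev, Maz'ya, and Shubin \cite{KMS1}, \cite{KMS2} found criteria
for discreteness and strict positivity, stated in terms of local magnetic ground state
energies or of an infimum over gauges. To our knowledge, no effective potential that
is sharp for all fields was previously available.

Our approach combines a second variation argument for maps into the three-sphere,
estimates of circulations over triangles, and an averaging procedure along straight
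segments which runs through all scales.

To state the results, let $\Gamma=\Gamma(x,y,z)$ be the closed polygonal path
$x\to y\to z\to x$, and let $P=P(x,y,z)$ be its length. If $\Gamma\subset\Omega$, we
set
$$
\Phi(x,y,z)=\oint_\Gamma\vec a\cdot d\ell,\qquad
\delta(x,y,z)=|1-e^{i\Phi(x,y,z)}|.
$$
These are defined for almost all such triples. If $\Gamma\not\subset\Omega$, we set
$\delta=0$. The {\it effective potential\/} of $\vec a$ is the gauge invariant
function
\begin{equation}\label{E:W}
W(x)=\int_{\R^n}\int_{\R^n}\frac{\delta(x,y,z)^2}{P(x,y,z)^{2n+2}}\,dy\,dz .
\end{equation}
We put $\HH=-\Delta+W$, so that
$$
\HH[u]=\int_\Omega(|\nabla u|^2+W|u|^2)\,dx .
$$
Both $\M[u]$ and $\HH[u]$ are also used for vector-valued $u$.

For a Hermitian form $\mathcal A$ on $C^\infty_0(\Omega)$, let $N(\mathcal A)$ be the
supremum of the dimensions of the subspaces on which $\mathcal A$ is negative
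definite. Let
$$
\lambda_k(\mathcal A)=\inf\{\lambda:\ N(\mathcal A-\lambda)\ge k\}
$$
be the min-max values of $\mathcal A$. If $\mathcal A$ is semibounded and closable,
those below the essential spectrum are the eigenvalues of the corresponding operator
with Dirichlet conditions.

Throughout the paper, $C\ge1$ denotes constants that depend {\it only on\/} $n$, and
$X\simeq Y$ means $C^{-1}Y\le X\le CY$.

\begin{main1} Let $\Omega\subseteq\R^n$ be open, $n\ge2$, and let
$\vec a\in L^2_{\rm loc}(\Omega)^n$ be real-valued. Then
$W\in L^1_{\rm loc}(\Omega)$, and the following statements hold.

{\rm(i)} There is a map $\Psi\in W^{1,2}_{\rm loc}(\Omega;\C^2)$ with $|\Psi|=1$
a.e.\ such that
\begin{equation}\label{E:equiv}
\M[u]\simeq\HH[u\overline\Psi],\qquad \HH[u]\simeq\M[u\Psi],\qquad
u\in C^\infty_0(\Omega).
\end{equation}

{\rm(ii)} For every real-valued $q\in D'(\Omega)$,
\begin{equation}\label{E:count}
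\tfrac12\,N(C\,\HH+q)\le N(\M+q)\le 2\,N(C^{-1}\HH+q).
\end{equation}

{\rm(iii)} For every nonnegative $V\in L^1_{\rm loc}(\Omega)$,
\begin{equation}\label{E:eig}
\lambda_k(\M+V)\simeq\lambda_k(-\Delta+W+V),\qquad k=1,2,\ldots.
\end{equation}
\end{main1}

\begin{remark} Statement (i) contains the Hardy inequality
\begin{equation}\label{E:hardy}
\int_\Omega W|u|^2\,dx\le C\int_\Omega|\nabla_au|^2\,dx,\qquad
u\in C^\infty_0(\Omega).
\end{equation}
By (ii), $\M+q\ge0$ implies $C\HH+q\ge0$. Thus, up to a constant depending on $n$,
{\it every\/} lower bound for $\M$ by a potential follows from (\ref{E:hardy}) and
the diamagnetic inequality.
\end{remark}

\begin{remark} The comparison is up to constant factors. It gives neither sharp
constants nor the fine structure of the spectrum, such as the degeneracy of Landau
levels.
\end{remark}

The solution of problem (\ref{E:fb}) is stated in terms of the capacity
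$$
{\rm cap}_W(e)=\inf\{\HH[f]:\ f\in{\rm Lip}_0(\Omega),\ f\ge1\ {\rm on}\ e\}
$$
of compact sets $e\subset\Omega$. Here ${\rm Lip}_0(\Omega)$ is the class of real
Lipschitz functions with compact support in $\Omega$.

\begin{main2} Let $\Omega$ and $\vec a$ be as in Theorem~{\rm I}, and let
$q\in D'(\Omega)$ be complex-valued. The following statements are equivalent.

{\rm(i)} $q$ is form bounded with respect to $\M$, i.e., {\rm(\ref{E:fb})} holds.

{\rm(ii)} $q$ is form bounded with respect to $-\Delta+W$.

{\rm(iii)} $q={\rm div}\,\vec h+\nu$, where $\vec h\in L^2_{\rm loc}(\Omega)^n$,
$\nu$ is a complex Radon measure, and, for all compact $e\subset\Omega$,
\begin{equation}\label{E:cap}
\int_e|\vec h|^2\,dx+|\nu|(e)\le{\rm const}\;{\rm cap}_W(e).
\end{equation}

If $q$ is a nonnegative measure, one can take $\vec h=0$ and $\nu=q$.
\end{main2}

Two examples show how (\ref{E:W}) accounts for known effects of quite different
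kinds. For the Aharonov--Bohm potential $\vec a=\alpha|x|^{-2}(-x_2,x_1)$ in
$\R^2\setminus\{0\}$, the flux is $\pm2\pi\alpha$ if $\Gamma$ surrounds the origin,
and zero otherwise. By homogeneity,
$$
W(x)=c\,\sin^2(\pi\alpha)\,|x|^{-2}
$$
with an absolute constant $c>0$. This is comparable to the weight of Laptev and Weidl
\cite{LW}, uniformly in $\alpha$.

If $B$ is a polynomial of degree at most $d$ on $\R^n$, then $W(x)$ is comparable to
$w(x)=\sum_\alpha|\partial^\alpha B(x)|^{2/(|\alpha|+2)}$, with constants depending
on $n$ and $d$. Indeed, after a translation and a dilation we may assume that $x=0$
and $w(0)=1$. These fields form a compact set, on which $W(0)$ is continuous. It is
also positive there. If $W(0)=0$, then by continuity all triangles with a vertex at
$0$ have zero flux. Hence so do all triangles, and $B=0$.

The main difficulty in Theorem~I is the upper bound for the magnetic energy, that is,
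the construction of good test functions. An ordinary gauge $e^{i\lambda}$ cannot
provide them even for a constant field (Remark~\ref{R:one}). We replace the circle of
phases by the sphere $S^3\subset\C^2$ and choose $\Psi$ by minimizing the magnetic
energy. In Sec.~\ref{Section 3} we show that $|\nabla_a\Psi|^2$ is then form bounded
with respect to $\M$, with an absolute constant. This already gives an effective
potential, though not an explicit one.

To identify it with $W$, we prove (\ref{E:hardy}) in Sec.~\ref{Section 4}. In
Sec.~\ref{Section 5} we construct, for any $f\ge0$, a vector-valued function of
modulus $f$ whose magnetic energy is at most $C\HH[f]$. The construction starts from
a constant and averages it by parallel transport on smaller and smaller balls. The
mass lost at each step is put into a new component. The resulting errors are only
square summable over the scales, so they cannot be added up in the gradient. We
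therefore measure the energy by second differences along lines, for which the errors
are damped geometrically.

Theorem~II is proved in Sec.~\ref{Section 6}. In Sec.~\ref{Section 7} we treat
eigenvalues, infinitesimal form boundedness, and relative compactness. We also obtain
there a diamagnetic inequality for systems of interacting fermions.

\section{Preliminaries}\label{Section 2}

We write $\|\cdot\|$ for the $L^2$-norm. Functions with compact support in $\Omega$
are extended by zero to $\R^n$. By Fubini's theorem, a null set meets almost every
segment in a set of zero length, and a function in $L^1_{\rm loc}(\Omega)$ is
integrable on almost every segment contained in $\Omega$. For nonsmooth data,
statements on segments and triangles are meant to hold almost everywhere.

Let $X(\Omega)$ be the class of bounded $W^{1,2}$ functions with compact support in
$\Omega$ and with values in a separable Hilbert space. An inequality
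\begin{equation}\label{E:ext}
\int_\Omega w\,|u|^2\,dx\le K\,\M[u],\qquad w\ge0,
\end{equation}
which holds on $C^\infty_0(\Omega)$ remains true on $X(\Omega)$ with the same $K$.
Indeed, suitable mollifications $u_j$ of a scalar $u\in X(\Omega)$ converge to $u$ in
$W^{1,2}$ and boundedly a.e. Hence $\vec a\,u_j\to\vec a\,u$ in $L^2$, and Fatou's
lemma applies. For vector-valued $u$ one sums over the components.

On the space of triples we use the symmetric measure
$dm=P^{-2n-2}\,dx\,dy\,dz$. Since $P\ge|x-y|+|x-z|$,
\begin{equation}\label{E:marg}
\int_{\R^n}P(x,y,z)^{-2n-2}\,dz\le C\,|x-y|^{-n-2}.
\end{equation}

\begin{lemma}\label{L:lin} For every $\vec b\in L^2(\R^n)^n$,
$$
\int\Big|\oint_\Gamma\vec b\cdot d\ell\Big|^2dm\le C\,\|\vec b\|^2 .
$$
\end{lemma}

\begin{proof} Put $y=x+h$ and $z=x+k$. As a function of $x$, the circulation is
obtained from $\vec b$ by the Fourier multiplier
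$$
\vec\mu(\xi;h,k)=\oint_{\Gamma(0,h,k)}e^{i\xi\cdot w}\,dw .
$$
By Plancherel's theorem, it suffices to bound
$\iint|\vec\mu|^2P^{-2n-2}\,dh\,dk$ uniformly in $\xi$. This integral is homogeneous
of degree zero in $\xi$, so we take $|\xi|=1$.

Since $\oint dw=0$, we have $|\vec\mu|\le P^2$, and the region $P\le1$ contributes at
most $C$. Integration over each side gives
$$
|\vec\mu|\le P\sum_{v\in\{h,\,k,\,k-h\}}\min\Big(1,\frac2{|\xi\cdot v|}\Big).
$$
For $r\ge1$, the integral of the square of each minimum over $\{P\le2r\}$ is at most
$Cr^{2n-1}$. So the region $r<P\le2r$ contributes at most $C/r$. We conclude by
summing over $r=1,2,4,\ldots$.
\end{proof}

The next lemma controls all nonlinear error terms. Estimates for square roots like
the one it contains are well known; cf.\ \cite{LV}, \cite{Mi}.

\begin{lemma}\label{L:root} Let $f\ge0$ be Lipschitz on $\R^n$, and let
$g\in L^2(\R^n)$ satisfy $g\ge|\nabla f|$ a.e. Set
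$$
I=\oint_{\Gamma(x,y,z)}g\,ds,\qquad
R(x,y,z)=\min\Big(f(x),\frac{I^2}{f(x)}\Big),
$$
with $R=0$ if $f(x)=0$. Then
$$
\int R^2\,dm+\iint\frac{|\sqrt{f(x)}-\sqrt{f(y)}|^4}{|x-y|^{n+2}}\,dx\,dy
\le C\,\|g\|^2 .
$$
\end{lemma}

\begin{proof} Let $I_{xy}=\int_{[x,y]}g\,ds$ and
$S(x,y)=\min(f(x),I_{xy}^2/f(x))$. For $y=x+t\omega$, $|\omega|=1$, we have
$I_{xy}\le t\,g^*_\omega(x)$, where $g^*_\omega$ is the one-dimensional
Hardy--Littlewood maximal function of $g$ in the direction $\omega$. For positive
numbers $A$ and $G$,
$$
\int_0^\infty\min\Big(A,\frac{t^2G^2}{A}\Big)^2\frac{dt}{t^3}=G^2 .
$$
Consequently,
\begin{equation}\label{E:S}
\iint\frac{S(x,y)^2}{|x-y|^{n+2}}\,dx\,dy
\le\int_{S^{n-1}}\|g^*_\omega\|^2\,d\omega\le C\,\|g\|^2 .
\end{equation}
Note that $|f(x)-f(y)|\le I_{xy}$. If $f(x)\ge f(y)$, it follows that
$|\sqrt{f(x)}-\sqrt{f(y)}|^2\le S(x,y)$. By symmetry, this proves the estimate for
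the square root.

Next,
$$
R\le3S(x,y)+3S(x,z)+3\min\big(f(x),I_{yz}^2/f(x)\big).
$$
If $I_{xy}\ge f(x)/2$, the last minimum is at most $f(x)\le4S(x,y)$. Otherwise
$\frac12f(x)\le f(y)\le\frac32f(x)$, and it is at most $2S(y,z)$. The estimate for
$R$ now follows from (\ref{E:marg}), (\ref{E:S}), and the symmetry of $m$.
\end{proof}

For a real $\vec a\in C^\infty_0(\R^n)^n$, parallel transport along segments is given
by
$$
U(x,y)=\exp\Big(-i\int_0^1\vec a(x+t(y-x))\cdot(y-x)\,dt\Big).
$$
Clearly $U(x,x)=1$ and
\begin{equation}\label{E:cocycle}
|U(x,y)\,U(y,z)-U(x,z)|=\delta(x,y,z).
\end{equation}
These phase factors are standard in the magnetic Weyl calculus \cite{MP}, and they
were used in \cite{NV} to describe traces of magnetic Sobolev functions. We set
$$
T_hu(x)=U(x,x+h)\,u(x+h),\qquad \Delta^2_{a,h}=T_h+T_{-h}-2 .
$$

\begin{lemma}\label{L:second} Let $\vec a\in C^\infty_0(\R^n)^n$ be real, and let $u$
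be an $L^2$ function on $\R^n$ with values in a separable Hilbert space. Then
$$
\int_{\R^n}\|\Delta^2_{a,h}u\|^2\,\frac{dh}{|h|^{n+2}}=c_n\,\|\nabla_au\|^2,
$$
where $c_n>0$ depends only on $n$. In particular, $u\in W^{1,2}$ if the left-hand
side is finite.
\end{lemma}

\begin{proof} For $|\omega|=1$, the operators $T_{t\omega}$, $t\in\R$, form a
strongly continuous unitary group with generator $\omega\cdot\nabla_a$, understood in
the sense of distributions. By the spectral theorem,
$$
\int_0^\infty\|\Delta^2_{a,t\omega}u\|^2\,\frac{dt}{t^3}
=\|\omega\cdot\nabla_au\|^2\int_0^\infty(2\cos t-2)^2\,\frac{dt}{t^3},
$$
where both sides may be infinite. If they are finite for almost every $\omega$, then
$\nabla_au\in L^2$. It remains to integrate over $\omega$.
\end{proof}

\section{Reduction to an electric potential}\label{Section 3}

In this section we construct the gauge $\Psi$. The proof sums the second variation
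over a basis of the target space. This device comes from the theory of stable
harmonic maps into spheres \cite{Le}, \cite{SU}. Maps into $S^3$ that minimize a
covariant Dirichlet energy have been used to compute Clebsch variables in fluid
mechanics \cite{CKPS}.

\begin{theorem}\label{T:gauge} Let $\vec a\in L^2_{\rm loc}(\Omega)^n$ be real. There
is a map $\Psi\in W^{1,2}_{\rm loc}(\Omega;\C^2)$ with $|\Psi|=1$ a.e.\ such that
\begin{equation}\label{E:gauge}
\int_\Omega|\nabla_a\Psi|^2\,|u|^2\,dx\le9\int_\Omega|\nabla_au|^2\,dx,\qquad
u\in C^\infty_0(\Omega).
\end{equation}
\end{theorem}

\begin{proof} Suppose first that $\Omega$ is bounded and smooth, and that
$\vec a\in L^2(\Omega)^n$. Let $\Psi$ minimize $\int_\Omega|\nabla_a\Psi|^2dx$ among
all $\Psi\in W^{1,2}(\Omega;\C^2)$ with $|\Psi|=1$. A minimizer exists. Indeed, a
minimizing sequence $\Psi_j$ is bounded in $W^{1,2}$, so a subsequence converges
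weakly and a.e., and then $\vec a\otimes\Psi_j$ converges in $L^2$.

Put $G=|\nabla_a\Psi|$ and $D_j=\partial_j-ia_j$. Let $\langle\cdot,\cdot\rangle$ be
the Hermitian product on $\C^2$, linear in the first argument, and let
$(\cdot,\cdot)$ be its real part. For $\zeta\in C^\infty_0(\Omega;\C^2)$ and small
real $\epsilon$, put $w=\Psi+\epsilon\zeta$. Then $w/|w|$ is a competitor, and
$$
\Big|\nabla_a\frac w{|w|}\Big|^2=\frac{|\nabla_aw|^2-|\nabla|w||^2}{|w|^2}.
$$
With $p=(\Psi,\zeta)$ we have $|w|^2=1+2\epsilon p+\epsilon^2|\zeta|^2$. We expand
the right-hand side in $\epsilon$; the remainder is $O(\epsilon^3)$ in $L^1$. The
coefficient of $\epsilon^2$ is
$$
Q(\zeta)=|\nabla_a\zeta|^2-|\nabla p|^2-4p\sum_j(D_j\Psi,D_j\zeta)
+G^2\,(4p^2-|\zeta|^2).
$$
By minimality, $\int_\Omega Q(\zeta)\,dx\ge0$.

Let $e_1,\ldots,e_4$ be an orthonormal basis of $\C^2$ over $\R$, and take
$\zeta=u\,e_\alpha$ with $u\in C^\infty_0(\Omega)$. The corresponding functions
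$p_\alpha=(\bar u\Psi,e_\alpha)$ are the real coordinates of $\bar u\Psi$. Hence
$\sum_\alpha(4p_\alpha^2-|u|^2)=0$, and
$$
\sum_\alpha p_\alpha\sum_j(D_j\Psi,(D_ju)\,e_\alpha)=Y,\qquad
Y=\Re\sum_j\bar u\,D_ju\,\langle\Psi,D_j\Psi\rangle .
$$
Furthermore, $\partial_j(\bar u\Psi)=\overline{D_ju}\,\Psi+\bar u\,D_j\Psi$. Since
$|\Psi|=1$, the number $\langle\Psi,D_j\Psi\rangle$ is purely imaginary. It follows
that
$$
\sum_\alpha|\nabla p_\alpha|^2=|\nabla(\bar u\Psi)|^2=|\nabla_au|^2+G^2|u|^2-2Y .
$$
Combining these identities, we obtain
$$
\sum_\alpha Q(u\,e_\alpha)=3\,|\nabla_au|^2-G^2|u|^2-2Y .
$$
Since $|Y|\le G\,|u|\,|\nabla_au|$, integration gives
$$
\|Gu\|^2\le3\,\|\nabla_au\|^2+2\,\|Gu\|\,\|\nabla_au\| .
$$
This means that $\|Gu\|\le3\,\|\nabla_au\|$.

In the general case, exhaust $\Omega$ by smooth open sets $\Omega_j\Subset\Omega$,
and let $\Psi_j$ be a minimizer on $\Omega_j$. By (\ref{E:gauge}) on $\Omega_j$, the
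sequence $\Psi_j$ is bounded in $W^{1,2}$ on each relatively compact open subset of
$\Omega$. A subsequence converges to some $\Psi$ weakly in $W^{1,2}_{\rm loc}$ and
a.e. Then $|\Psi|=1$, and $u\nabla_a\Psi_j\to u\nabla_a\Psi$ weakly in $L^2$ for each
$u\in C^\infty_0(\Omega)$. Thus (\ref{E:gauge}) follows by lower semicontinuity.
\end{proof}

With $G=|\nabla_a\Psi|$, the product rules
$$
\nabla(u\overline\Psi)=\nabla_au\otimes\overline\Psi+u\,\overline{\nabla_a\Psi},
\qquad \nabla_a(u\Psi)=\nabla u\otimes\Psi+u\,\nabla_a\Psi
$$
give
\begin{equation}\label{E:prod}
\big|\,|\nabla(u\overline\Psi)|-|\nabla_au|\,\big|\le G|u|,\qquad
\big|\,|\nabla_a(u\Psi)|-|\nabla u|\,\big|\le G|u| .
\end{equation}
In particular, we have a version of the diamagnetic inequality in which the map
$u\mapsto|u|$ is replaced by a {\it linear\/} map:
\begin{equation}\label{E:lindia}
|u\overline\Psi|=|u|,\qquad
\|\nabla(u\overline\Psi)\|\le4\,\|\nabla_au\|,\qquad u\in C^\infty_0(\Omega).
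\end{equation}

\begin{remark}\label{R:one} Two components are necessary in Theorem~\ref{T:gauge},
whatever the constant. Let $B=1$ on $\R^2$, and let $\psi\in W^{1,2}_{\rm loc}$ be
scalar with $|\psi|=1$. The Jacobian of $\psi$ vanishes, so the field
$\Im(\bar\psi\,\nabla_a\psi)$ has curl $-1$. By Stokes' theorem,
$\int_{|x|<r}|\nabla_a\psi|^2dx\ge c\,r^4$. On the other hand, an inequality like
(\ref{E:gauge}), tested on the magnetic translates of one bump function, would bound
this integral by ${\rm const}\;r^2$ for $r\ge1$.
\end{remark}

\section{An estimate for the flux through triangles}\label{Section 4}

\begin{proposition}\label{P:hardy} Inequality {\rm(\ref{E:hardy})} holds. In
particular, $W\in L^1_{\rm loc}(\Omega)$.
\end{proposition}

\begin{proof} Let $u\in C^\infty_0(\Omega)$, $f=|u|$, and $g=|\nabla_au|$. Define
$$
\vec b=\Im(\bar u\,\nabla_au)/|u|
$$
where $u\ne0$, and $\vec b=0$ elsewhere. Then $|\vec b|\le g$ and $|\nabla f|\le g$
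a.e. With $I$ and $R$ as in Lemma~\ref{L:root}, we claim that
\begin{equation}\label{E:point}
f(x)\,\delta(x,y,z)\le\Big|\oint_\Gamma\vec b\cdot d\ell\Big|+8R(x,y,z).
\end{equation}

We may assume that $f(x)>0$. If $I>f(x)/2$, then $R\ge f(x)/4$, and (\ref{E:point})
holds because $\delta\le2$.

Suppose that $I\le f(x)/2$, so that $R=I^2/f(x)$. On $\Gamma$ we have
$|f-f(x)|\le I$, and hence $f\ge f(x)/2$. Thus $\Gamma\subset\Omega$, and on $\Gamma$
$$
\vec b/f=\Im(\nabla u/u)-\vec a .
$$
The circulation of $\Im(\nabla u/u)$ is an integer multiple of $2\pi$. Therefore
$\delta\le|\oint_\Gamma f^{-1}\vec b\cdot d\ell|$, and
$$
f(x)\,\delta\le\Big|\oint_\Gamma\vec b\cdot d\ell\Big|
+\oint_\Gamma g\,\frac{|f(x)-f|}{f}\,ds
\le\Big|\oint_\Gamma\vec b\cdot d\ell\Big|+\frac{2I^2}{f(x)} .
$$
This proves (\ref{E:point}). We square it and integrate with respect to $m$.
Lemmas~\ref{L:lin} and \ref{L:root} give $\int Wf^2dx\le C\|g\|^2$.
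\end{proof}

\section{Functions with prescribed modulus and small magnetic energy}\label{Section 5}

The following lemma is the main step of the paper. Its proof is an iteration of
Campanato type, carried out in the radial gauge centered at each point.

\begin{lemma}\label{L:main} Let $\vec a\in C^\infty_0(\R^n)^n$ be real, and let $W$
be its effective potential on $\R^n$. For every nonnegative
$f\in{\rm Lip}_0(\R^n)$ there is a function $u\in X(\R^n)$ such that
$$
|u|=f\ \ {\rm a.e.},\qquad \M[u]\le C\,\HH[f].
$$
\end{lemma}

\begin{proof} We may assume that $f\not\equiv0$. Choose $s_0$ so large that
$s_0^{-1}\|f\|\le\|\nabla f\|$. Let $s_k=\vartheta^ks_0$, where
$\vartheta\in(0,\frac12]$ will be chosen below depending only on $n$. Until then, $C$
is independent of $\vartheta$, and $C_\vartheta$ may depend on $n$ and $\vartheta$.

\smallskip
{\it Step 1. The construction.} Fix a real even function
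$\varphi\in C^\infty_0(\R^n)$, supported in the unit ball, with $\|\varphi\|=1$. Put
$\varphi_k(x)=s_k^{-n/2}\varphi(x/s_k)$. Let $\mathfrak H_0=\C$ and
$\mathfrak H_{k+1}=\mathfrak H_k\oplus L^2(\R^n)$. We regard these as increasing
subspaces of one separable Hilbert space.

For $v\in\mathfrak H_k$ and $\xi\in L^2(\R^n)$ of norm at most one, define
$$
\mathcal N(v,\xi)=\big(\sqrt{2-|v|^2}\;v,\ (1-|v|^2)\,\xi\big)\in\mathfrak H_{k+1}.
$$
This map is Lipschitz with an absolute constant, and it has the following properties:
\begin{align*}
|\mathcal N(v,\xi)|&=1 &&\text{if } |\xi|=1,\\
\mathcal N(v,\xi)&=v &&\text{if } |v|=1,\\
\mathcal N(\lambda v,\lambda\xi)&=\lambda\,\mathcal N(v,\xi)
&&\text{if } \lambda\in\C,\ |\lambda|=1 .
\end{align*}
We define continuous maps $\Psi_k:\R^n\to\mathfrak H_k$ with $|\Psi_k|=1$ by
$\Psi_0=1$ and
$$
\Psi_{k+1}(y)=\mathcal N(v_k(y),\xi_k(y)),
$$
where
$$
v_k(y)=\int\varphi_k(y-z)^2\,U(y,z)\,\Psi_k(z)\,dz,\qquad
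\xi_k(y)=\varphi_k(y-\cdot)\,U(y,\cdot).
$$
Note that $|v_k(y)|\le1$, and that $\xi_k(y)$ is a unit vector of $L^2(\R^n)$.

\smallskip
{\it Step 2. A pointwise estimate.} Fix $x\in\R^n$. Let $B_k$ be the ball of radius
$2s_k$ centered at $x$, and put
$$
F_k(y)=U(x,y)\,\Psi_k(y).
$$
Define nonnegative numbers $\beta_k$, $\gamma_k$, $d_k$, which depend on $x$, by
\begin{align*}
\beta_k^2&=\min_A\frac1{|B_k|}\int_{B_k}|F_k(y)-F_k(x)-A(y-x)|^2\,dy,\\
\gamma_k^4&=\frac1{|B_k|}\int_{B_k}|F_k(y)-F_k(x)|^4\,dy,\\
d_k^2&=\frac1{|B_k|^2}\int_{B_k}\int_{B_k}\delta(x,y,z)^2\,dy\,dz .
\end{align*}
The minimum is over all real-linear maps $A:\R^n\to\mathfrak H_k$. Clearly
$\beta_k\le\gamma_k\le2$. We set $b_k=\beta_k+\gamma_k^2$ and claim that, for a
suitable $\vartheta$,
\begin{equation}\label{E:bsum}
\sum_{k\ge0}s_k^{-2}\,b_k(x)^2\le C\,\big(W(x)+s_0^{-2}\big).
\end{equation}

By the last property of $\mathcal N$,
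$$
F_{k+1}(y)=\mathcal N\big(U(x,y)v_k(y),\,U(x,y)\xi_k(y)\big).
$$
We compare this function with $\widetilde F=\mathcal N(\tilde v,\tilde\xi)$, where
$$
\tilde v(y)=\int\varphi_k(y-z)^2\,F_k(z)\,dz,\qquad
\tilde\xi(y)=\varphi_k(y-\cdot)\,U(x,\cdot).
$$
It follows from (\ref{E:cocycle}) and Schwarz's inequality that both
$|U(x,y)v_k(y)-\tilde v(y)|$ and $|U(x,y)\xi_k(y)-\tilde\xi(y)|$ are at most
$$
\varepsilon(y)=\Big(\int\varphi_k(y-z)^2\,\delta(x,y,z)^2\,dz\Big)^{1/2}.
$$
Since $\varepsilon(x)=0$, we get
\begin{equation}\label{E:err}
F_{k+1}(x)=\widetilde F(x),\qquad
|F_{k+1}(y)-\widetilde F(y)|\le C\,\varepsilon(y).
\end{equation}
If $y\in B_{k+1}$, then $|y-x|\le s_k$, and $\varphi_k(y-\cdot)$ is supported in
$B_k$. As $\varepsilon\le2$, this gives
\begin{equation}\label{E:err2}
\frac1{|B_{k+1}|}\int_{B_{k+1}}(\varepsilon^2+\varepsilon^4)\,dy
\le C_\vartheta\,d_k^2 .
\end{equation}

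Next we estimate the derivatives of $\widetilde F$ for $|y-x|\le s_k$. Subtracting
from $F_k$ a constant or an affine function under the integral sign, we obtain
$$
s_k|\nabla\tilde v|\le C\gamma_k,\qquad s_k^2|\nabla^2\tilde v|\le C\beta_k .
$$
Since $|F_k|=1$, the function $\sigma=1-|\tilde v|^2$ can be written as
$$
\sigma(y)=\frac12\iint\varphi_k(y-z)^2\,\varphi_k(y-z')^2\,
|F_k(z)-F_k(z')|^2\,dz\,dz' .
$$
Hence $s_k^j|\nabla^j\sigma|\le C\gamma_k^2$ for $j=0,1,2$. Also,
$s_k^j|\nabla^j\tilde\xi|\le C$ for $j=0,1,2$. Applying the Leibniz rule to
$\widetilde F=(\sqrt{1+\sigma}\,\tilde v,\ \sigma\tilde\xi)$, we conclude that
$$
s_k|\nabla\widetilde F|\le C\gamma_k,\qquad
s_k^2|\nabla^2\widetilde F|\le C\,b_k .
$$
Therefore, for $y\in B_{k+1}$,
\begin{gather*}
|\widetilde F(y)-\widetilde F(x)|\le C\vartheta\,\gamma_k,\\
|\widetilde F(y)-\widetilde F(x)-\nabla\widetilde F(x)(y-x)|\le C\vartheta^2\,b_k .
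\end{gather*}
Together with (\ref{E:err}) and (\ref{E:err2}), this yields
$$
\gamma_{k+1}\le C\vartheta\,\gamma_k+C_\vartheta\,d_k^{1/2},\qquad
\beta_{k+1}\le C\vartheta^2\,b_k+C_\vartheta\,d_k .
$$
Thus $b_{k+1}\le C_1\vartheta^2\,b_k+C_\vartheta\,d_k$, where $C_1\ge1$ depends only
on $n$. We now fix $\vartheta=1/(2C_1)$ and obtain
$$
\frac{b_{k+1}}{s_{k+1}}\le\frac12\,\frac{b_k}{s_k}+C\,\frac{d_k}{s_k}.
$$
Since $b_0\le6$, Young's inequality for sequences gives
$$
\sum_k s_k^{-2}b_k^2\le Cs_0^{-2}+C\sum_k s_k^{-2}d_k^2 .
$$
If $y,z\in B_k$, then $P(x,y,z)\le8s_k$. The sum of $s_k^{-2n-2}$ over all $k$ with
$8s_k\ge P$ is at most $CP^{-2n-2}$. Hence $\sum_ks_k^{-2}d_k^2\le CW(x)$, which
proves (\ref{E:bsum}).

\smallskip
{\it Step 3. Convergence.} By (\ref{E:bsum}) and the choice of $s_0$,
\begin{equation}\label{E:fb2}
\sum_{k\ge0}s_k^{-2}\,\|f\,b_k\|^2\le C\,\HH[f].
\end{equation}
The right-hand side is finite by Lemma~\ref{L:lin}. Since $\varphi_k^2$ is even and
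has integral one,
$$
|v_k(x)-\Psi_k(x)|=\Big|\int\varphi_k(x-z)^2\,(F_k(z)-F_k(x))\,dz\Big|
\le C\beta_k(x).
$$
As $\Psi_k(x)=\mathcal N(\Psi_k(x),\xi_k(x))$, it follows that
$|\Psi_{k+1}-\Psi_k|\le Cb_k$. By (\ref{E:fb2}), the functions $u_k=f\Psi_k$ converge
in $L^2$ to a function $u$ with $|u|=f$ a.e. Moreover,
$$
s_k^{-1}\|u-u_k\|\le C\sum_{j\ge k}\vartheta^{\,j-k}\,s_j^{-1}\|f\,b_j\|,
$$
and therefore
\begin{equation}\label{E:tail}
\sum_{k\ge0}s_k^{-2}\,\|u-u_k\|^2\le C\,\HH[f].
\end{equation}

\smallskip
{\it Step 4. The energy.} We apply Lemma~\ref{L:second}. The operator
$\Delta^2_{a,h}$ has norm at most $4$ on $L^2$. So the region $|h|>s_0$ contributes
at most $Cs_0^{-2}\|f\|^2\le C\HH[f]$. In the shell
$\Sigma_k=\{s_{k+1}<|h|\le s_k\}$ we replace $u$ by $u_k$. By (\ref{E:tail}), the
total error is at most $C\HH[f]$. It remains to show that
\begin{equation}\label{E:last}
\sum_{k\ge0}\int_{\Sigma_k}\|\Delta^2_{a,h}u_k\|^2\,\frac{dh}{|h|^{n+2}}
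\le C\,\HH[f].
\end{equation}

With $F_k$ centered at $x$ as in Step 2, we have the identity
\begin{align*}
\Delta^2_{a,h}u_k(x)={}&\big(f(x+h)+f(x-h)-2f(x)\big)\,F_k(x)\\
&+f(x)\,\big(F_k(x+h)+F_k(x-h)-2F_k(x)\big)\\
&+\sum_\pm\big(f(x\pm h)-f(x)\big)\big(F_k(x\pm h)-F_k(x)\big).
\end{align*}
Put $r_\pm=|\sqrt{f(x\pm h)}-\sqrt{f(x)}|$. Then
$|f(x\pm h)-f(x)|\le r_\pm^2+2r_\pm\sqrt{f(x)}$. So each term of the last sum has
norm at most
$$
3r_\pm^2+f(x)\,|F_k(x\pm h)-F_k(x)|^2 .
$$
By the definitions of $\beta_k$ and $\gamma_k$,
\begin{align*}
\int_{\Sigma_k}|\Delta^2_{a,h}u_k(x)|^2\,\frac{dh}{|h|^{n+2}}
\le{}&C\,s_k^{-2}f(x)^2\,b_k(x)^2\\
&+C\int_{\Sigma_k}\big(|\Delta^2_{0,h}f(x)|^2+r_+^4+r_-^4\big)\frac{dh}{|h|^{n+2}} .
\end{align*}
We integrate in $x$ and sum over $k$. The first term is estimated by (\ref{E:fb2}).
The others are at most $C\|\nabla f\|^2$, by Lemma~\ref{L:second} with $\vec a=0$ and
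by Lemma~\ref{L:root} with $g=|\nabla f|$. This proves (\ref{E:last}).
\end{proof}

\begin{proposition}\label{P:upper} Let $\Omega$ be open, and let
$\vec a\in L^2_{\rm loc}(\Omega)^n$ be real. For every nonnegative
$f\in{\rm Lip}_0(\Omega)$ there is a function $u\in X(\Omega)$ with $|u|=f$ a.e.\ and
$\M[u]\le C\,\HH[f]$.
\end{proposition}

\begin{proof} Assume that $f\not\equiv0$. Let $K={\rm supp}\,f$ and
$\vec a\,'=\chi_K\,\vec a\in L^2(\R^n)^n$. Let $\delta'$ and $W'$ correspond to
$\vec a\,'$ on $\R^n$. If $\Gamma\subset K$, then $\delta'=\delta$. Otherwise $f$
vanishes at some point of $\Gamma$. In the notation of Lemma~\ref{L:root} with
$g=|\nabla f|$, we then have $I\ge f(x)$, so that $f(x)\delta'\le2f(x)=2R$. Hence
$$
\int W'f^2\,dx\le\int Wf^2\,dx+4\int R^2\,dm\le C\,\HH[f].
$$

Choose a real $\vec b\in C^\infty_0(\R^n)^n$ with
$\|f\|_{L^\infty}^2\|\vec b-\vec a\,'\|^2\le\HH[f]$. Let $\delta_b$ and $W_b$
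correspond to $\vec b$ on $\R^n$. We have
$\delta_b\le\delta'+|\oint_\Gamma(\vec b-\vec a\,')\cdot d\ell|$. So
Lemma~\ref{L:lin} gives $\int W_bf^2dx\le C\HH[f]$.

By Lemma~\ref{L:main}, there is a function $u$ with $|u|=f$ and
$\|\nabla_bu\|^2\le C\HH[f]$. It is supported in $K$. Therefore
$$
\|\nabla_au\|\le\|\nabla_bu\|+\|f\|_{L^\infty}\|\vec b-\vec a\,'\|
\le C\,\HH[f]^{1/2}. \qedhere
$$
\end{proof}

We can now prove the first statement of the main theorem.

\begin{proof}[Proof of Theorem~{\rm I\,(i)}] Let $\Psi$ be given by
Theorem~\ref{T:gauge}, and let $G=|\nabla_a\Psi|$. By that theorem,
Proposition~\ref{P:hardy}, and the extension principle for (\ref{E:ext}),
\begin{equation}\label{E:GW}
\int_\Omega(G^2+W)\,|v|^2\,dx\le C\,\M[v],\qquad v\in X(\Omega).
\end{equation}
Let $u\in C^\infty_0(\Omega)$. We apply (\ref{E:GW}) to three functions of modulus
$|u|$: to $u$, to $u\Psi$, and to the function given by Proposition~\ref{P:upper} for
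$f=|u|$. Since $\HH[\,|u|\,]$ exceeds neither $\HH[u]$ nor $\HH[u\overline\Psi]$, we
obtain
$$
\int_\Omega(G^2+W)\,|u|^2\,dx\le
C\,\min\big(\M[u],\ \M[u\Psi],\ \HH[u],\ \HH[u\overline\Psi]\big).
$$
Together with (\ref{E:prod}), this gives all four inequalities in (\ref{E:equiv}).
\end{proof}

\section{Form boundedness with respect to the magnetic Laplacian}\label{Section 6}

To work with distributional potentials we need smooth gauges. We use a theorem of
Bethuel and Zheng \cite{BZ}: if $M$ is a compact manifold, possibly with boundary,
and $1\le p<k$, then $C^\infty(M;S^k)$ is dense in $W^{1,p}(M;S^k)$.

We apply it with $p=2$ and $k=3$. For each smooth open set $\Omega'\Subset\Omega$,
there are smooth maps $\Psi^{(j)}:\Omega'\to S^3$ that converge to $\Psi$ in
$W^{1,2}(\Omega')$ and a.e. By dominated convergence,
\begin{equation}\label{E:smooth}
\HH[u\overline{\Psi^{(j)}}]\to\HH[u\overline\Psi],\qquad
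\M[u\Psi^{(j)}]\to\M[u\Psi],\qquad u\in C^\infty_0(\Omega').
\end{equation}

\begin{proposition}\label{P:transfer} Let $q\in D'(\Omega)$ and $\epsilon,K\ge0$. If
\begin{equation}\label{E:eps}
|\langle q,|u|^2\rangle|\le\epsilon\,\M[u]+K\|u\|^2,\qquad u\in C^\infty_0(\Omega),
\end{equation}
then the same inequality holds with $C\epsilon\,\HH[u]$ in place of
$\epsilon\,\M[u]$. This remains true when the roles of $\M$ and $\HH$ are
interchanged.
\end{proposition}

\begin{proof} Apply (\ref{E:eps}) to the two components of $u\Psi^{(j)}$ and add.
Since $|u\Psi^{(j)}|=|u|$, this gives
$$
|\langle q,|u|^2\rangle|\le\epsilon\,\M[u\Psi^{(j)}]+K\|u\|^2 .
$$
Now use (\ref{E:smooth}) and (\ref{E:equiv}). For the converse, use
$u\overline{\Psi^{(j)}}$.
\end{proof}

The next lemma is Maz'ya's capacitary criterion \cite{M} for the form $\HH$. We
include its short proof.

\begin{lemma}\label{L:cap} A nonnegative Radon measure $\mu$ on $\Omega$ satisfies
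\begin{equation}\label{E:trace}
\int_\Omega|u|^2\,d\mu\le K\,\HH[u],\qquad u\in C^\infty_0(\Omega),
\end{equation}
if and only if $\mu(e)\le K'\,{\rm cap}_W(e)$ for all compact $e\subset\Omega$. The
least constants $K$ and $K'$ are comparable.
\end{lemma}

\begin{proof} By mollification, (\ref{E:trace}) extends to ${\rm Lip}_0(\Omega)$.
This gives the capacitary condition. Conversely, let $f=|u|$, and for
$k\in\mathbb Z$ let $f_k=\min((2^{1-k}f-1)_+,1)$. Then $f_k=1$ on $\{f\ge2^k\}$ and
$f_k=0$ on $\{f\le2^{k-1}\}$. Hence
$$
\int f^2\,d\mu\le4\sum_k4^k\mu\{f\ge2^k\}\le4K'\sum_k4^k\,\HH[f_k]
\le CK'\,\HH[f],
$$
and $\HH[f]\le\HH[u]$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm II}] Statements (i) and (ii) are equivalent by
Proposition~\ref{P:transfer}. The assertion on nonnegative measures follows from
Lemma~\ref{L:cap}.

If (iii) holds, then $|\vec h|^2dx+|\nu|$ satisfies (\ref{E:trace}). So (ii) follows
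from
$$
|\langle q,|u|^2\rangle|\le2\,\|\vec h\,u\|\,\|\nabla u\|+\int_\Omega|u|^2\,d|\nu| .
$$

To deduce (iii) from (ii), we take the logarithmic derivative of a positive solution,
as in Jaye, Maz'ya, and Verbitsky \cite{JMV}. The real and imaginary parts of $q$
satisfy (ii) separately. After multiplying by a constant, we may therefore assume
that $q$ is real and $|\langle q,|u|^2\rangle|\le\frac12\HH[u]$.

Exhaust $\Omega$ by smooth open sets $\Omega_j\Subset\Omega$. Let $q_j$ and $W_j$ be
the convolutions of $q$ and $W$ with the same nonnegative mollifier. We take its
radius less than ${\rm dist}\,(\Omega_j,\partial\Omega)$ and tending to zero. Put
$\HH_j=-\Delta+W_j$. Averaging the hypothesis over translates of $u$, we obtain
$$
\Big|\int q_j|u|^2\,dx\Big|\le\tfrac12\,\HH_j[u],\qquad u\in C^\infty_0(\Omega_j).
$$
Thus $\HH_j-q_j$ has smooth coefficients and a positive first Dirichlet eigenvalue in
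$\Omega_j$. By the maximum principle, the solution $v_j$ of $(\HH_j-q_j)v_j=0$ with
$v_j=1$ on $\partial\Omega_j$ is positive. The field $\vec h_j=-\nabla\log v_j$
satisfies
\begin{equation}\label{E:ric}
q_j={\rm div}\,\vec h_j+W_j-|\vec h_j|^2 .
\end{equation}
Multiplying by $|u|^2$ and integrating, we get
$$
\|\vec h_ju\|^2\le2\,\|\vec h_ju\|\,\|\nabla u\|+\tfrac32\,\HH_j[u].
$$
Hence $\|\vec h_ju\|^2\le7\,\HH_j[u]$.

For fixed $u$ we have $\HH_j[u]\to\HH[u]$. So, along a subsequence,
$\vec h_j\to\vec h$ weakly in $L^2_{\rm loc}(\Omega)$, and $|\vec h_j|^2dx$ converges
vaguely to a measure $\mu\ge|\vec h|^2dx$. This measure satisfies (\ref{E:trace})
with $K=7$. Passing to the limit in (\ref{E:ric}), we obtain
$q={\rm div}\,\vec h+\nu$ with $\nu=W\,dx-\mu$. Now (\ref{E:cap}) follows from
Lemma~\ref{L:cap}.
\end{proof}

\begin{remark} Let $V\in L^1_{\rm loc}(\Omega)$ be nonnegative. Adding
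$\int V|u|^2dx$ to both sides of (\ref{E:equiv}), we see that Theorem~II holds, with
the same proof, for $\M+V$ and $W+V$ in place of $\M$ and $W$.
\end{remark}

\section{Eigenvalues, infinitesimal form boundedness, and relative compactness}
\label{Section 7}

\begin{proof}[Proof of Theorem~{\rm I\,(ii)}] Let $\M+q$ be negative definite on a
finite-dimensional subspace $S\subset C^\infty_0(\Omega)$. By (\ref{E:equiv}),
$$
C^{-1}\HH[u\overline\Psi]+\langle q,|u|^2\rangle<0,\qquad u\in S\setminus\{0\}.
$$
The convergence in (\ref{E:smooth}) is uniform on the unit sphere of $S$. Hence the
same inequality holds for some smooth $\Psi^{(j)}$ in place of $\Psi$.

The map $u\mapsto u\overline{\Psi^{(j)}}$ is linear and injective. It sends $S$ into
$S'\oplus S'$ for some finite-dimensional $S'\subset C^\infty_0(\Omega)$. The direct
sum of two copies of $C^{-1}\HH+q$ is negative definite on its image. By Sylvester's
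law of inertia, $\dim S\le2N(C^{-1}\HH+q)$.

This proves the second inequality in (\ref{E:count}). The first is obtained in the
same way from the map $u\mapsto u\Psi^{(j)}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm I\,(iii)}] Write $\mu_k=\lambda_k(\HH+V)$. Since
$V\ge0$, it follows from (\ref{E:count}) that, for $\lambda>0$,
\begin{align*}
N(\M+V-\lambda)&\le2N(\HH+V-C\lambda),\\
N(\HH+V-\lambda)&\le2N(\M+V-C\lambda).
\end{align*}
Hence
$$
C^{-1}\mu_{\lceil k/2\rceil}\le\lambda_k(\M+V)\le C\,\mu_{2k}.
$$
It remains to show that $\mu_{2k}\le52\,\mu_k$.

Let $\lambda>\mu_k$. Choose a $k$-dimensional subspace $S\subset C^\infty_0(\Omega)$
on which $(\HH+V)[u]\le\lambda\|u\|^2$, and a vector $\xi\in\R^n$ with
$|\xi|=4\sqrt\lambda$. For $u,v\in S$, integration by parts gives
$$
\Big|\int e^{i\xi\cdot x}\,v\,\bar u\,dx\Big|
\le\frac{\|\nabla u\|\,\|v\|+\|u\|\,\|\nabla v\|}{|\xi|}\le\frac12\,\|u\|\,\|v\| .
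$$
So $w=u+e^{i\xi\cdot x}v$ satisfies $\|w\|^2\ge\frac12(\|u\|^2+\|v\|^2)$. In
particular, these functions form a space of dimension $2k$. On that space,
$$
(\HH+V)[w]\le\lambda\,(\|u\|+5\|v\|)^2\le52\,\lambda\,\|w\|^2 . \qedhere
$$
\end{proof}

We say that $q$ is {\it infinitesimally form bounded\/} with respect to $\M$ if, for
every $\epsilon>0$, inequality (\ref{E:eps}) holds with some $K=K(\epsilon)$. We say
that $q$ is {\it relatively compact\/} with respect to $\M$ if its form defines a
compact operator on the completion of $C^\infty_0(\Omega)$ in the norm
$(\M[u]+\|u\|^2)^{1/2}$.

\begin{corollary}\label{C:compact} Let $q\in D'(\Omega)$, and let
$V\in L^1_{\rm loc}(\Omega)$ be nonnegative.

{\rm(i)} $q$ is infinitesimally form bounded with respect to $\M$ if and only if it
is so with respect to $-\Delta+W$.

{\rm(ii)} $q$ is relatively compact with respect to $\M$ if and only if it is so with
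respect to $-\Delta+W$.

{\rm(iii)} The operator $\M+V$ with Dirichlet conditions has discrete spectrum if and
only if $-\Delta+W+V$ does. The same is true of strict positivity.
\end{corollary}

\begin{proof} Statement (i) follows from Proposition~\ref{P:transfer}, and (iii) from
(\ref{E:eig}).

In (ii) we may assume that $q$ is real. By Proposition~\ref{P:transfer}, its form is
bounded on one of the two completions if and only if it is bounded on the other. When
bounded, it is relatively compact with respect to $\M$ exactly when
$N(\M+1+tq)<\infty$ for all real $t$, and likewise for $\HH$. These two conditions
are equivalent by (\ref{E:count}).
\end{proof}

For example, let $\Omega=\R^n$, $n\ge3$, and fix $\gamma\in(0,1)$. Combine (iii) with
Molchanov's criterion, in the form proved by Maz'ya and Shubin \cite{MS}. It follows
that $\M+V$ has discrete spectrum if and only if, for every $d>0$,
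$$
\inf_F\int_{Q\setminus F}(W+V)\,dx\to\infty
$$
as the closed cube $Q$ of side $d$ goes to infinity. The infimum is over compact sets
$F\subset Q$ whose Newtonian capacity is at most $\gamma$ times that of $Q$. The
magnetic field enters this criterion only through the integral (\ref{E:W}).

We close with consequences of (\ref{E:lindia}) whose constants do not depend even on
the dimension. The proof of Theorem~I\,(ii) gives
\begin{equation}\label{E:dia}
N(\M+q)\le2\,N(-\tfrac1{16}\Delta+q)
\end{equation}
for every real $q\in D'(\Omega)$. So any upper bound for the number of bound states
carries over to all magnetic fields. One-sided comparisons of eigenvalues, with a
loss in the constant and in the index, were obtained from Kato's inequality by Gallot
and Meyer \cite{GM} and by Bordoni \cite{Bo}. For the transfer of power-type bounds
by semigroup domination, see \cite{Fr}.

Because the map in (\ref{E:lindia}) is linear and preserves the modulus, it also
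applies to fermions, for which the usual diamagnetic inequality for ground state
energies fails. Let $Q\in L^1_{\rm loc}(\Omega^K)$ be a real symmetric function of
$K$ particles. For a one-particle operator $\mathcal A$, let $E_s(\mathcal A)$ be the
infimum of the form of $\sum_{j=1}^K\mathcal A_{x_j}+Q$ over normalized antisymmetric
test functions of $K$ particles with $s$ spin states.

\begin{corollary}\label{C:fermi} For all $K$, $s$, and $Q$,
\begin{gather*}
E_s(\M)\ge E_{2s}(-\tfrac1{16}\Delta),\\
E_s(\M)\ge E_{2s}(C^{-1}\HH),\qquad E_{2s}(\M)\le E_s(C\,\HH).
\end{gather*}
\end{corollary}

\begin{proof} Take the tensor product of a wave function with
$\overline{\Psi(x_1)}\otimes\cdots\otimes\overline{\Psi(x_K)}$. This doubles the
number of spin states. It preserves antisymmetry and the pointwise norm, and hence
the potential energy. Now apply (\ref{E:lindia}) or (\ref{E:equiv}) in each variable
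separately. The new function is bounded, compactly supported, and in $W^{1,2}$, so
its mollifications approximate it in energy. This proves the first two inequalities.
For the third, use $\Psi$ in place of $\overline\Psi$.
\end{proof}

\end{document}
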